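\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\pair}[2]{\langle #1,#2\rangle}
\newcommand{\fall}[2]{#1^{\downarrow #2}}
\renewcommand{\i}{{\mathrm{i}}}
\def\d{\mathrm{d}}
\def\t{\mathfrak{t}}
\def\N{\mathcal{N}}
\def\E{\mathsf{E}}
\def\bC{\mathbb{C}}
\def\bZ{\mathbb{Z}}
\def\Ch{\textnormal{Ch}}
\def\ch{\textnormal{ch}}
\def\reg{\textnormal{reg}}
\def\rsum{\sideset{}{'}\sum}

\title{Brill--Noether existence in higher rank from Witten's formula}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\sloppy

\begin{abstract}
We use the fixed-point formula for intersection pairings on moduli spaces of flat connections to prove that Brill--Noether classes do not vanish. For each rank $r$ there is a constant $k_0$ such that every curve carries semistable bundles of Euler characteristic $\chi$ with $k$ independent sections, provided the Brill--Noether number is non-negative and $k,\,k-\chi\ge k_0$. Similar results hold for bundles with fixed determinant and for symplectic bundles. As a consequence, the Bertram--Feinberg--Mukai conjecture is true in all sufficiently large genera.
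\end{abstract}

\maketitle

\section{Introduction}
Let $\Sigma$ be a compact Riemann surface of genus $g\ge 2$, and let $\N$ be the moduli space of semistable bundles of rank $r\ge2$ and degree $d$ on $\Sigma$, or equivalently of projectively flat unitary connections. Atiyah and Bott \cite{AB} introduced natural classes on such spaces, and the intersection pairings of these classes are now known. In cohomology the formula was found by Witten \cite{Witten} and proved by Jeffrey--Kirwan \cite{JK} and Meinrenken \cite{Meinrenken}. In K-theory it is due to Teleman and Woodward \cite{TW}, and Loizides \cite{Loizides} proved a version for Hamiltonian loop group spaces. In each case the answer is a sum over the solutions of a formally deformed fixed-point equation.

These formulae have mostly been used to count theta functions and to prove vanishing theorems. Here we use them to prove that certain classes do \emph{not} vanish, and hence that certain bundles exist. The basic Atiyah--Bott class is the index of the family of Fredholm operators $\bar\partial_E$, of virtual rank $\chi=d-r(g-1)$. The kernel of $\bar\partial_E$ jumps along the \emph{Brill--Noether loci}
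\[ B_k=\{E\in \N\mid h^0(E)\ge k\}, \]
where points of $\N$ are represented by polystable bundles. Put $l=k-\chi$ and suppose $k,l\ge1$. The expected dimension of $B_k$ is the \emph{Brill--Noether number} $\beta=\dim\N-kl$. For line bundles, Kempf \cite{Kempf} and Kleiman--Laksov \cite{KL} proved that $\beta\ge 0$ implies $B_k\neq\emptyset$.

The extent to which this remains true in higher rank is a basic open question; see \cite{Newstead} for a survey. It can fail when $k$ is small \cite{BGN}. The main general existence theorem, due to Teixidor i Bigas \cite{T91} and Mercat \cite{Mercat}, builds bundles out of line bundles. Roughly speaking it applies when $\beta$ remains positive after $k$ and $l$ are rounded up to multiples of $r$, and so it usually misses a range of values of $\beta$ of length comparable to $k+l$. Much less is known when the determinant is fixed.

A much studied case is that of rank two bundles with determinant the canonical bundle $K$. Serre duality lowers the expected codimension to $k(k+1)/2$. Bertram--Feinberg \cite{BF} and Mukai \cite{Mukai} conjectured that on a general curve, the stable bundles of this kind with $h^0\ge k$ form a non-empty variety of dimension $3g-3-k(k+1)/2$ when this number is non-negative, and that there are none otherwise. Teixidor i Bigas \cite{T08} proved everything except non-emptiness. The conjecture predicts non-emptiness for $g$ above roughly $k^2/6$. It is known for $g$ above roughly $k^2/4$ \cite{T04}, improved to $11k^2/48$ in \cite{Zhang}, and for small $k$; see \cite{LNS,FJP}. The work closest to ours is that of Lange, Newstead and Strehl \cite{LNS,LNS2}. They reduced existence in rank two to the non-vanishing of a cohomology class, and verified this in a partial range by computing intersection numbers modulo a prime.

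Our two main results reach the exact threshold $\beta\ge0$.

\begin{theorem}
\label{t:main}
For each $r\ge2$ there is a constant $k_0=k_0(r)$ with the following property. Let $\Sigma$ be any curve of genus $g\ge2$, and let $\N$ be the moduli space of semistable bundles of rank $r$ and degree $d$, with either varying or fixed determinant. If
\[ k\ge k_0,\qquad l=k-\chi\ge k_0,\qquad \beta=\dim\N-kl\ge0, \]
then $B_k\subset\N$ is non-empty, of dimension at least $\beta$.
\end{theorem}
\noindent Here $\dim\N$ is $r^2(g-1)+1$, respectively $(r^2-1)(g-1)$. The constant does not depend on the genus or the degree. The bundles obtained are stable when $r$ and $d$ are coprime. Some lower bound on $k$ is needed: if $k<r$, $d=-1$ and $g$ is large, then $\beta\ge0$ but $B_k=\emptyset$.

The second theorem concerns bundles with a symplectic form $\wedge^2E\to K$. In rank two these are the bundles with canonical determinant.

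\begin{theorem}
\label{t:BFM}
For each even $r\ge2$ there is a constant $g_0=g_0(r)$ with the following property. Let $\Sigma$ be any curve of genus $g\ge g_0$, let $\N$ be the moduli space of semistable $K$-valued symplectic bundles of rank $r$, and let $k\ge1$. If
\[ \beta=\tfrac12r(r+1)(g-1)-\tfrac12k(k+1)\ge0, \]
then $B_k\subset \N$ is non-empty, of dimension at least $\beta$. Moreover the Bertram--Feinberg--Mukai conjecture holds for all $k$ in every genus $g\ge g_0(2)$.
\end{theorem}
\noindent We have not computed $k_0$ and $g_0$, and the values given by the proof would be very large. Thus finitely many cases of the conjecture are not settled here.

As in \cite{Kempf,KL,LNS}, we show that the virtual class of $B_k$ is non-zero. This class is a Schur function of the index bundle. Its degree is a sum of intersection numbers weighted by characters of a symmetric group, and the terms have both signs. Two ideas control the cancellation. First, in large genus one Weyl orbit of fixed points gives the generating function of the intersection numbers, up to an exponentially small error. Second, the characters satisfy linear recursions, and a maximum principle for these recursions shows that the contribution of this orbit is positive and larger than the error. The second step is modelled on the use of the Kirkwood--Salsburg equations to exclude zeros of partition functions \cite{Ruelle}, and on the perturbative analysis of loop equations for matrix models \cite{GM}.

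Section \ref{s:background} recalls the Brill--Noether classes and Witten's formula. Section \ref{s:characters} involves no geometry, and proves the positivity statement for characters. Section \ref{s:nonvanishing} estimates the fixed-point contributions and deduces the two theorems.

\bigskip

\noindent\textbf{Notation.} Cohomology has complex coefficients. We fix $p\in\Sigma$ and write $\omega\in H^2(\Sigma)$ for its class. The group $G$ is $SU(r)$ or $Sp(r/2)\subset SU(r)$, with diagonal Cartan subalgebra $\t_\bC\subset\bC^r$ and Weyl group $W$. The set of regular weights is $\Lambda^\reg$, the half sum of the positive roots is $\rho$, and their product is $\Delta$.

A partition $\nu$ has size $|\nu|$ and has $\#\nu$ parts, and $(a,\nu)$ is the result of adding a part $a$. If $\nu$ has $m_a$ parts equal to $a$, then $z_\nu=\prod a^{m_a}m_a!$. Given quantities $y_1,y_2,\ldots$ we write $y_\nu=\prod y_{\nu_i}$. Finally $\fall{n}{j}=n(n-1)\cdots(n-j+1)$.

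\section{Background on moduli spaces and intersection pairings}\label{s:background}
In this section we reduce the existence problem to the non-vanishing of one intersection number, and state the formula that computes it.

\subsection{Moduli spaces.}
We treat three cases together:
\begin{enumerate}[(I)]
\item bundles of rank $r$ and degree $d$;
\item bundles of rank $r$ with a fixed determinant of degree $d$;
\item $K$-valued symplectic bundles of rank $r$, so that $d=r(g-1)$ and $\chi=0$.
\end{enumerate}
Let $\N$ be the projective moduli space of semistable objects and let $N=\dim\N$. Then $g\le N\le r^2g$. Put $G=SU(r)$ in cases (I), (II) and $G=Sp(r/2)$ in case (III).

Since $\N$ may be singular, we pass to a nearby symplectic quotient. Choose $\gamma_0\in\t$ with $\exp(\gamma_0)=e^{2\pi\i d/r}\in G$. A \emph{tope} is a component of the complement in $\t$ of the hyperplanes spanned by coroots and their translates under the coroot lattice. Fix a tope whose closure contains $\gamma_0$. We make these choices depend only on $G$ and on $d$ modulo $r$. Let $\gamma$ be a generic point of the tope close to $\gamma_0$, and let $M$ be the orbifold of flat $G$-connections on $\Sigma\setminus\{p\}$ whose holonomy around $p$ is conjugate to $\exp(\gamma)$.

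By \cite{MS,BR}, $M$ is the smooth proper stack of stable parabolic bundles of type (II) or (III), with a full flag at $p$ (isotropic in case (III)) and nearly equal weights. The underlying bundles are semistable. In cases (II), (III) put $X=M$. In case (I) put $X=M\times J$, where $J$ is the Jacobian, and twist the universal bundle by a Poincar\'e bundle trivialized along $J\times\{p\}$. In all cases we obtain a family $E$ on $X\times\Sigma$ and a classifying morphism $X\to\N$.

Write the Chern roots of $E^*$ as
\[ x_i+\phi-\tfrac dr\omega,\qquad i=1,\ldots,r. \]
In case (I), $\phi\in H^1(J)\otimes H^1(\Sigma)$ comes from the Poincar\'e bundle, and $\phi^2=-2\theta\omega$ with $\int_Je^{\theta}=1$. In the other cases $\phi=\theta=0$. The $x_i$ satisfy the linear equations defining $\t_\bC$. Hence a $W$-invariant polynomial $P$ on $\t_\bC$ defines a class $\widehat P\in H^*(M\times\Sigma)$, whose restriction to $M\times\{p\}$ we denote by $P$. The flag splits the Chern roots at $p$, so $\Delta$ also defines a class on $M$. For $\alpha\in H^*(X)$ put
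\[ \langle\alpha\rangle=\int_X\alpha\,\Delta. \]
Only the component of $\alpha$ of degree $2N$ contributes.

\subsection{Brill--Noether classes.}
Let $V=-R\Gamma(\Sigma,E)$, a K-theory class on $X$. Define a partition $\sigma$ with $k$ rows and a constant $\kappa$ by
\[ \sigma=(l,\ldots,l),\ \ \kappa=1\quad\text{in cases (I), (II)};\qquad \sigma=(k,\ldots,2,1),\ \ \kappa=\tfrac12\quad\text{in case (III)}. \]
Put $n=|\sigma|$ and $L=\sigma_1+k$, so that $\beta=N-n$ and $|\chi|\le L$. From now on we assume $n\le N$. Let $p_a=(-1)^{a-1}\kappa\, a!\,\ch_a(V)$. By Grothendieck--Riemann--Roch,
\begin{equation}
\label{e:GRR}
p_a=-\frac{\kappa}{a+1}\int_\Sigma\sum_i(x_i+\phi)^{a+1}+\frac{\kappa\chi}{r}\sum_ix_i^a\Big|_{p}.
\end{equation}
Let $\psi^\sigma$ be the irreducible character of the symmetric group $S_n$ labelled by $\sigma$, and let $f^\sigma$ be its dimension. Evaluating the Schur function on the power sums $p_a$ gives a class
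\begin{equation}
\label{e:Schur}
s_\sigma=\sum_{|\nu|=n}\frac{\psi^\sigma(\nu)}{z_\nu}\,p_\nu\in H^{2n}(X).
\end{equation}

\begin{lemma}
\label{l:criterion}
If $\langle s_\sigma\,p_1^{\beta}\rangle\ne0$, then $B_k$ is non-empty and $\dim B_k\ge\beta$.
\end{lemma}
\begin{proof}
Let $Z\subset X$ be the locus where $h^0\ge k$. Its image in $\N$ lies in $B_k$. In cases (I), (II), $Z$ is a degeneracy locus with Thom--Porteous class $\det(c_{l+j-i}(V))_{i,j\le k}=s_\sigma$ \cite[Theorem 14.4]{Fulton}. In case (III), $Z$ is the locus where two Lagrangian subbundles meet in dimension at least $k$ \cite{Mukai}. Its class is the Schur $Q$-polynomial $Q_\sigma(c(V))$ \cite{PR}, which equals $2^ks_\sigma$ because $\sigma$ is a staircase \cite[III.8, Example 3]{Macdonald}. So in all cases $s_\sigma$ vanishes on $X\setminus Z$.

The class $p_1$ is a multiple of the pullback of the theta class of $\N$ \cite{DN}. If $B_k$ is empty or has dimension less than $\beta$, then $p_1^\beta$ vanishes on a neighborhood of $Z$, and therefore $s_\sigma p_1^\beta=0$.
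\end{proof}

\subsection{Witten's formula.}
Let $R$ be a rational function on $\t^*_\bC$ with poles only on the root hyperplanes. The Fourier series $\sum_{\lambda\in\Lambda^\reg}R(\lambda)e^{2\pi\i\pair{\lambda}{\cdot}}$ is a distribution on $\t$ that agrees with a polynomial on each tope. Let $\sum'_\lambda R(\lambda)$ be the value at $\gamma_0$ of the polynomial belonging to our tope. If the series converges absolutely, then
\begin{equation}
\label{e:convergent}
\rsum_\lambda R(\lambda)=\sum_{\lambda\in\Lambda^\reg}R(\lambda)e^{2\pi\i\pair{\lambda}{\gamma_0}}.
\end{equation}
Szenes \cite{Szenes} proved that in general $\sum'R$ is a finite sum of iterated residues at $0$ of $R$ times meromorphic functions that do not depend on $R$, and whose poles near $0$ lie on the root hyperplanes. Each iterated residue is an integral over a fixed small torus. Thus there are a compact set $\Gamma\subset\t^*_\bC$, disjoint from the root hyperplanes, and a complex measure $\d m$ on $\Gamma$, such that for all $R$
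\begin{equation}
\label{e:Szenes}
\rsum_\lambda R(\lambda)=\int_\Gamma R\,\d m.
\end{equation}

\begin{theorem}[\cite{Witten,JK,Meinrenken}]
\label{t:Witten}
Let $P,Q,F$ be formal power series in auxiliary variables $y$, whose coefficients are $W$-invariant polynomials on $\t_\bC$. Suppose $P|_{y=0}=\frac\kappa2\sum x_i^2$. For regular $\lambda$, let $\xi=\xi_\lambda(y)$ be the formal solution of $\d P(\xi)=2\pi\i\lambda$, and let $P''$ be the Hessian of $P$ at $\xi$. Then
\[ \int_M\Delta\,F\,\exp\Big(-\int_\Sigma(\widehat P+\phi\widehat Q)\Big)
=c\rsum_\lambda\frac{F(\xi)\det(P'')^{g-1}}{\Delta(\xi)^{2g-2}}\;e^{-\theta\,(P'')^{-1}(\d Q(\xi),\d Q(\xi))}, \]
where $\sum'$ is applied to each coefficient, and $c\ne0$ is independent of $P,Q,F$.
\end{theorem}

\begin{remark}
The formula is often written as a sum over irreducible characters evaluated at $\exp(\gamma)$, with an exponent that deforms the symplectic class of $M$. That exponent differs from ours by a term linear in $\gamma-\gamma_0$. The form above results from applying the Weyl character formula and letting $\gamma\to\gamma_0$ inside the tope. The term $\phi\widehat Q$ inserts the odd Atiyah--Bott classes and is present only in case (I). The equation for $\xi$ is the cohomological counterpart of the fixed-point equation in \cite{TW,Loizides}.
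\end{remark}

\section{Normalized characters and a positivity theorem}\label{s:characters}
In this section we assemble the coefficients in \eqref{e:Schur} into a linear functional on power series. We then show that the functional is positive on a class of exponentials. Throughout, $\sigma$ is a rectangle or a staircase as above, and $n\le N$.

\subsection{Recursions for characters.}
The \emph{normalized characters} of $\sigma$ are
\[ \Ch_\nu=\fall{n}{|\nu|}\,\psi^\sigma(\nu,1^{n-|\nu|})/f^\sigma\quad\text{if }|\nu|\le n,\qquad \Ch_\nu=0\quad\text{if }|\nu|>n. \]
Directly from the definition,
\begin{equation}
\label{e:rec1}
\Ch_{(1,\nu)}=(n-|\nu|)\,\Ch_\nu.
\end{equation}
Call a positive integer $a$ \emph{allowed} if $a<L$ and, in the case of the staircase, $a$ is odd. Put $(u,v)=(l-k,1)$ for the rectangle and $(u,v)=(0,\frac12)$ for the staircase. The next lemma is a form of the known Virasoro constraints for the Laguerre and Br\'ezin--Gross--Witten matrix models (cf. \cite{Alexandrov} for the latter). We include its short proof.

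\begin{lemma}
\label{l:recursion}
If $a$ is not allowed, then $\Ch_{(a,\nu)}=0$. If $a\ge2$ is allowed, then
\begin{equation}
\label{e:rec2}
\Ch_{(a,\nu)}=u\,\Ch_{(a-1,\nu)}-v\sum_{\substack{b+c=a-1\\ b,c\ge1}}\Ch_{(b,c,\nu)}-\sum_j\nu_j\,\Ch_{\nu[j]},
\end{equation}
where $\nu[j]$ is obtained from $\nu$ by replacing $\nu_j$ with $\nu_j+a-1$.
\end{lemma}
\begin{proof}
In this proof $p_a=z_1^a+\cdots+z_k^a$. Put $A=\prod_{i<j}(z_i-z_j)$ and $h_i=\sigma_i+k-i$. For a symmetric power series $f$, let $[f]$ be the coefficient of $z^h$ in $fA$. The Frobenius character formula says $\Ch_\nu=[p_\nu e^{p_1}]/[e^{p_1}]$.

The coefficient of $z^h$ in $z_i^afA$ vanishes if $a\ge L$, since $h_i<L$. For the staircase it also vanishes if $a>0$ is even. Indeed $h=(2k-1,\ldots,3,1)$, so $h_i-a$ is either negative or equal to another $h_j$, and $fA$ is antisymmetric. This proves the first claim.

Now let $f=p_\nu e^{p_1}$ and $a\ge2$. We have
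\[ \sum_iz_i^a\partial_if=\Big(p_ap_\nu+\sum_j\nu_jp_{\nu[j]}\Big)e^{p_1},\qquad
\sum_iz_i^a\partial_i\log A=\frac12\sum_{\substack{b+c=a-1\\ b,c\ge1}}p_bp_c+\Big(k-\frac a2\Big)p_{a-1}. \]
For any Laurent series $\Omega$, the residue (the coefficient of $\prod z_i^{-1}$) of $\sum_i\partial_i(z_i^a\Omega)$ is zero. For the rectangle take $\Omega=fA^2\prod z_i^{-k-l}$, whose residue is $\pm k!\,[f]$ by antisymmetry. The total coefficient of $p_{a-1}$ is $a+(2k-a)-(k+l)=k-l$, and \eqref{e:rec2} follows. For the staircase take $\Omega=fA\prod z_i^{-h_i-1}$. Since $a-1$ is even, the terms $z_i^{a-1}\Omega$ have no residue, and the remaining terms give \eqref{e:rec2}.
\end{proof}

\subsection{The character functional.}
\begin{definition}
Let $\E$ be the linear functional on formal power series in $y_1,y_2,\ldots$ given by
\[ \E[y_\nu]=\Ch_\nu/\fall{N}{|\nu|}\quad\text{if }|\nu|\le N,\qquad \E[y_\nu]=0\quad\text{otherwise}. \]
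For $s>0$ and a series $f=\sum f_\nu y_\nu$, put
\[ \|f\|_s=\sum_\nu|f_\nu|\,100^{\#\nu}s^{|\nu|-\#\nu}. \]
We call $|\nu|-\#\nu$ the \emph{weight} of $y_\nu$.
\end{definition}
The series of finite norm form a Banach algebra in which $\|y_a\|_s=100s^{a-1}$. The following estimate is crude compared with the character bounds of \cite{FS} for small $\nu$, but it has the uniformity in $\nu$ that we need.

\begin{lemma}
\label{l:moments}
Let $0<s\le1$ and suppose $L\le(s/900)^4N$. Then for all $\nu$,
\[ |\E[y_\nu]|\le100^{-|\nu|}\|y_\nu\|_s. \]
In particular $|\E[f]|\le\|f\|_s$ for every series $f$.
\end{lemma}
\begin{proof}
Put $\epsilon=(s/900)^4$. We claim that
\[ |\Ch_\nu|\le\epsilon^{-\#\nu/2}(3\epsilon^{1/2}N)^{|\nu|}. \]
This is clear if $\Ch_\nu=0$ or if all parts of $\nu$ equal $1$. Otherwise $|\nu|\le N$, and we apply \eqref{e:rec2} to a part $a\ge2$ and use induction on $|\nu|$. Relative to the claimed bound, the three terms on the right are at most
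\[ \frac{L}{3\epsilon^{1/2}N},\qquad\frac{L\,\epsilon^{-1/2}}{3\epsilon^{1/2}N},\qquad\frac{N\epsilon^{1/2}}{3\epsilon^{1/2}N}. \]
Each is at most $\frac13$, which proves the claim.

If $\nu$ has no part equal to $1$, then $\#\nu\le|\nu|/2$. Since $\fall{N}{j}\ge(N/e)^j$ for $j\le N$, the claim gives
\[ |\E[y_\nu]|\le(9\epsilon^{1/4})^{|\nu|}=(s/100)^{|\nu|}\le100^{-|\nu|}\|y_\nu\|_s. \]
Adding a part equal to $1$ does not change $100^{-|\nu|}\|y_\nu\|_s$, and by \eqref{e:rec1} it does not increase $|\E[y_\nu]|$.
\end{proof}

We next rewrite the recursions in terms of $\E$. Define derivations and polynomials
\[ D_a=\sum_{b\ge1}b\,y_{b+a-1}\frac{\partial}{\partial y_b},\qquad U_1=n,\qquad U_a=u\,y_{a-1}-v\sum_{\substack{b+c=a-1\\ b,c\ge1}}y_by_c\quad(a\ge2). \]
The derivation $D=D_1$ multiplies $y_\nu$ by $|\nu|$. For every allowed $a\ge1$ and every series $f$,
\begin{equation}
\label{e:loop}
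\E\big[y_a(N+1-a-D)f\big]=\E\big[U_af-D_af\big].
\end{equation}
To see this take $f=y_\nu$. If $a+|\nu|\le N+1$, then \eqref{e:loop} is \eqref{e:rec1} or \eqref{e:rec2} divided by $\fall{N}{(a+|\nu|-1)}$. If $a+|\nu|>N+1$, then both sides vanish.

\subsection{Positivity.}
The functional $\E$ takes both signs on monomials, and Lemma \ref{l:moments} gives only upper bounds. The following lower bound is the key step of the article. It allows exponents $H$ whose norm is proportional to $N$.

\begin{theorem}
\label{t:positivity}
Let $0<s\le1$ and suppose $L\le(s/900)^4N$. Let $H$ be a series with real coefficients and no constant term, such that $\|DH\|_s\le N/10$. Then
\[ e^{-\|H\|_s}\le\E[e^H]\le e^{\|H\|_s}. \]
\end{theorem}
\begin{proof}
We omit the subscript $s$, and note that $\|H\|\le\|DH\|\le N/10$. For $t\in[0,1]$ put
\[ Z(t)=\E[e^{tH}],\qquad Z_\nu(t)=\E[y_\nu e^{tH}],\qquad S(t)=\max_\nu\frac{|Z_\nu(t)|}{\|y_\nu\|}. \]
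The maximum exists because $Z_\nu=0$ for $|\nu|>n$. For every series $f$ we have
\begin{equation}
\label{e:Sbound}
|\E[fe^{tH}]|\le S(t)\,\|f\|.
\end{equation}
We claim that
\begin{equation}
\label{e:maxprinciple}
S(t)\le\max\big(|Z(t)|,e^{-N}\big).
\end{equation}

First let $|\nu|>N/4$. By Lemma \ref{l:moments},
\[ |Z_\nu|\le100^{-|\nu|}e^{\|H\|}\|y_\nu\|\le100^{-N/4}e^{N/10}\|y_\nu\|\le e^{-N}\|y_\nu\|. \]

Next consider a non-empty partition $(a,\nu)$ of size at most $N/4$. If $a$ is not allowed, then $Z_{(a,\nu)}=0$. Otherwise \eqref{e:loop} with $f=y_\nu e^{tH}$ gives
\begin{equation}
\label{e:SD}
(N+1-a-|\nu|)\,Z_{(a,\nu)}=\E\Big[\big(t\,y_ay_\nu DH+U_ay_\nu-D_ay_\nu-t\,y_\nu D_aH\big)e^{tH}\Big].
\end{equation}
For any $f$ we have $\|D_af\|\le s^{a-1}\|Df\|=\frac1{100}\|y_a\|\,\|Df\|$. Also $\|U_a\|\le\frac N{100}\|y_a\|$. For $a=1$ this says $n\le N$, and for $a\ge2$ it follows from $\|U_a\|\le(L/s+100L/s^2)\|y_a\|$. So \eqref{e:Sbound} and \eqref{e:SD} imply
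\[ \frac{3N}4\,|Z_{(a,\nu)}|\le\Big(\frac N{10}+\frac N{100}+\frac N{400}+\frac N{1000}\Big)S\,\|y_ay_\nu\|, \]
and hence $|Z_{(a,\nu)}|\le\frac12S\|y_ay_\nu\|$. If $S\ne0$, the maximum is therefore attained either at the empty partition or at a partition of size greater than $N/4$. This proves \eqref{e:maxprinciple}.

The function $Z$ is real, $Z(0)=1$, and $|Z'|=|\E[He^{tH}]|\le S\|H\|$. By \eqref{e:maxprinciple}, $|Z'|\le\|H\|Z$ as long as $Z\ge e^{-N}$. On the largest interval $[0,t_0]\subset[0,1]$ where $Z\ge e^{-N}$, we obtain
\[ e^{-t\|H\|}\le Z(t)\le e^{t\|H\|}. \]
In particular $Z(t_0)\ge e^{-N/10}>e^{-N}$, and so $t_0=1$.
\end{proof}

\section{Non-vanishing of Brill--Noether classes}\label{s:nonvanishing}
In this section we apply the functional $\E$ to Witten's formula, and prove the theorems of the introduction. We assume $L\le N$, so that $|\chi|\le r^2g$. Constants $C,C_1,\ldots$ and implied constants depend only on $r$.

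\subsection{The generating function.}
Define a polynomial in the variables $y_a$, $a\ge2$, by
\[ \Phi(y)=\Big\langle\exp\Big(p_1+\sum_{a\ge2}\frac{y_ap_a}{a}\Big)\Big\rangle=\sum_{\nu}\frac{\langle p_\nu\,p_1^{N-|\nu|}\rangle}{z_\nu\,(N-|\nu|)!}\,y_\nu. \]
The sum is over partitions of size at most $N$ with no part equal to $1$. Separating the parts equal to $1$ in \eqref{e:Schur} gives $s_\sigma=\frac{f^\sigma}{n!}\sum_\nu z_\nu^{-1}\Ch_\nu\,p_\nu\,p_1^{n-|\nu|}$, summed over such partitions of size at most $n$. Therefore
\begin{equation}
\label{e:pairing}
\langle s_\sigma\,p_1^\beta\rangle=\frac{f^\sigma}{n!}\,N!\;\E[\Phi],\qquad\langle p_1^N\rangle=N!\;\Phi(0).
\end{equation}

To compute $\Phi$, put
\[ w(x)=\kappa\Big(\frac{x^2}2+\sum_{a\ge2}\frac{y_ax^{a+1}}{a(a+1)}\Big),\qquad P=\sum_iw(x_i),\quad Q=\sum_iw'(x_i),\quad T=\sum_iw''(x_i). \]
At $y=0$ we have $Q=0$ on $\t_\bC$ and $T=\kappa r$. By \eqref{e:GRR} and $\phi^2=-2\theta\omega$,
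\[ p_1+\sum_{a\ge2}\frac{y_ap_a}a=-\int_\Sigma(\widehat P+\phi\widehat Q)+\theta T+\frac\chi rQ. \]
Apply Theorem \ref{t:Witten} with $F=\exp(\theta T+\frac\chi rQ)$, expanded in powers of $\theta$, and in case (I) integrate over $J$. For some constant $c'\ne0$ the result is
\begin{equation}
\label{e:Phi}
\Phi=c'\rsum_\lambda\Phi_\lambda,\qquad\Phi_\lambda=q(\lambda)^{2-2g}e^{H_\lambda},\qquad q(\lambda)=\prod_{\alpha>0}\frac{\pair{\lambda}{\alpha^\vee}}{\pair{\rho}{\alpha^\vee}},
\end{equation}
where
\begin{equation}
\label{e:H}
\begin{split}
H_\lambda={}&(g-1)\log\frac{\det P''}{\det P_0''}-(2g-2)\log\frac{\Delta(\xi)}{\Delta(\xi_0)}+\frac\chi rQ(\xi)\\
&+g\log\frac{T(\xi)-(P'')^{-1}(\d Q(\xi),\d Q(\xi))}{\kappa r}.
\end{split}
\end{equation}
The subscript $0$ denotes the value at $y=0$, and the last term is present only in case (I). The series $H_\lambda$ has no constant term. It is $W$-invariant in $\lambda$, and for $\lambda\in\Lambda^\reg$ its complex conjugate is $H_{-\lambda}$. Since $-\rho\in W\rho$, the series $H_\rho$ has real coefficients.

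\subsection{Estimates for the fixed-point contributions.}
\begin{lemma}
\label{l:Hbound}
There is a constant $C$ such that, for all $\lambda\in\Lambda^\reg\cup\Gamma$ and all $s>0$ with $Cs|\lambda|^2\le1$,
\[ \|H_\lambda\|_s\le Cs|\lambda|^2g. \]
\end{lemma}
\begin{proof}
The point $\xi_0$ is the image of $\lambda$ under a fixed $W$-equivariant linear isomorphism. On $\Lambda^\reg\cup\Gamma$ the quantities $|\lambda|$ and $|\alpha(\xi_0)|$, for $\alpha$ a root, are bounded below by a positive constant. The equation $\d P(\xi)=2\pi\i\lambda$ reads
\begin{equation}
\label{e:fixed}
\xi=\xi_0-\kappa\,(P_0'')^{-1}\sum_{a\ge2}\frac{y_a}a\sum_ix_i(\xi)^a\,\d x_i.
\end{equation}
Regard $\xi$ as a vector with entries in the Banach algebra. On the ball $\|\xi-\xi_0\|_s\le1$ we have $\|x_i(\xi)\|_s\le C_1|\lambda|$. If $s|\lambda|^2$ is small, then the sum in \eqref{e:fixed} and its derivative in $\xi$ have norm
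\[ O\Big(\sum_{a\ge2}s^{a-1}(C_1|\lambda|)^a\Big)=O(s|\lambda|^2). \]
So the right hand side of \eqref{e:fixed} is a contraction of the ball. Its fixed point is the formal solution, and $\|\xi-\xi_0\|_s=O(s|\lambda|^2)$.

The same geometric series shows that $P''-P_0''$, $Q(\xi)$, $\d Q(\xi)$ and $T(\xi)-\kappa r$ have norm $O(s|\lambda|^2)$. Hence the argument of each logarithm in \eqref{e:H} is $1+O(s|\lambda|^2)$. The coefficients in \eqref{e:H} are $O(g)$, and the lemma follows.
\end{proof}

The radius of convergence in Lemma \ref{l:Hbound} shrinks as $\lambda$ grows, so \eqref{e:Phi} cannot be estimated term by term. Instead we use the lattice sum \eqref{e:convergent} in low weight and the integral \eqref{e:Szenes} in high weight.

\begin{proposition}
\label{p:dominant}
There is an $s_0>0$, depending only on $r$, such that for $s\le s_0$ and $g\ge r+2$,
\[ \Phi=c''\big(e^{H_\rho}+\Psi\big),\qquad c''\ne0,\qquad\|\Psi\|_s=O(e^{-g/2}). \]
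\end{proposition}
\begin{proof}
Write $f=f^-+f^+$, where $f^-$ contains the monomials of weight at most $g/2$. For any $s,s'>0$,
\begin{equation}
\label{e:rescale}
\|f^-\|_s\le\max(1,s/s')^{g/2}\|f\|_{s'},\qquad\text{and}\quad\|f^+\|_s\le(s/s')^{g/2}\|f\|_{s'}\ \text{ if }s\le s'.
\end{equation}

By Lemma \ref{l:Hbound} there is a fixed $s'$ such that $\|\Phi_\lambda\|_{s'}\le C_2^g$ for $\lambda$ in the compact set $\Gamma\cup\{\rho\}$. For $s$ small, \eqref{e:rescale} gives $\|\Phi_\lambda^+\|_s\le e^{-g}$ on this set. By \eqref{e:Szenes}, both $\Phi^+/c'$ and $(e^{H_\rho})^+$ have norm $O(e^{-g})$.

Now let $\lambda\in\Lambda^\reg$. By the Weyl dimension formula $|q(\lambda)|$ is a positive integer, equal to $1$ only on $W\rho$. Each $\pair{\lambda}{\alpha^\vee}$ is a non-zero integer, so $|\lambda|\le C_3|q(\lambda)|$. Put $s'=(10C|\lambda|^2)^{-1}$. Then $\|e^{H_\lambda}\|_{s'}\le e^{g/10}$ by Lemma \ref{l:Hbound}. If $s\le(10CC_3^2)^{-1}$, then $s/s'\le q(\lambda)^2$, and \eqref{e:rescale} gives
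\[ \|\Phi_\lambda^-\|_s\le e^{g/10}|q(\lambda)|^{2-g}. \]
The series $\sum|q(\lambda)|^{-r}$ converges, because $\dim\t<r$. Hence \eqref{e:convergent} applies to the coefficients of $\Phi_\lambda^-$, and
\[ \sum_{\lambda\notin W\rho}\|\Phi^-_\lambda\|_s\le e^{g/10}\,2^{r+2-g}\sum_{\lambda}|q(\lambda)|^{-r}=O(e^{-g/2}). \]
On $W\rho$ we have $\Phi_\lambda=e^{H_\rho}$. The phase $e^{2\pi\i\pair{\lambda}{\gamma_0}}$ is constant there, since $\exp(\gamma_0)$ is central. The result follows with $c''=c'|W|e^{2\pi\i\pair{\rho}{\gamma_0}}$.
\end{proof}

\subsection{The degree of the Brill--Noether class.}
For line bundles $p_a=0$ when $a\ge2$, so $s_\sigma=\frac{f^\sigma}{n!}p_1^n$. This is Castelnuovo's formula. In higher rank the corresponding statement about degrees holds up to a subexponential positive factor.

\begin{theorem}
\label{t:nonvanishing}
For every $r\ge2$ and $\delta>0$ there is an $\epsilon>0$ such that the following holds in each of the cases \textnormal{(I)--(III)}. If $n\le N$ and $L\le\epsilon N$, then $\langle p_1^N\rangle\ne0$ and
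\[ e^{-\delta g}\,\frac{f^\sigma}{n!}\ \le\ \frac{\langle s_\sigma\,p_1^{\beta}\rangle}{\langle p_1^N\rangle}\ \le\ e^{\delta g}\,\frac{f^\sigma}{n!}. \]
\end{theorem}
\begin{proof}
We may assume $\delta\le\frac15$. By Lemma \ref{l:Hbound} there is an $s\le\min(1,s_0)$, depending only on $r$ and $\delta$, with $\|H_\rho\|_{2s}\le\delta g/2$. A monomial $y_\nu$ of weight $m\ge1$ that does not involve $y_1$ has $|\nu|\le2m\le2^m$. Therefore
\[ \|H_\rho\|_s\le\|DH_\rho\|_s\le\|H_\rho\|_{2s}\le\delta g/2\le N/10. \]
Let $\epsilon\le(s/900)^4$. Theorem \ref{t:positivity} gives $e^{-\delta g/2}\le\E[e^{H_\rho}]\le e^{\delta g/2}$. By Proposition \ref{p:dominant} and Lemma \ref{l:moments},
\[ \E[\Phi]=c''\big(\E[e^{H_\rho}]+O(e^{-g/2})\big),\qquad\Phi(0)=c''\big(1+O(e^{-g/2})\big). \]
Since $2\le L\le\epsilon r^2g$, decreasing $\epsilon$ forces $g$ to be as large as we wish. Then $\Phi(0)\ne0$, and the ratio $\E[\Phi]/\Phi(0)$, which is rational, lies between $e^{-\delta g}$ and $e^{\delta g}$. Now apply \eqref{e:pairing}.
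\end{proof}

\subsection{Existence theorems.}
Fix $\epsilon$ as in Theorem \ref{t:nonvanishing} for $\delta=1$.

\begin{proof}[Proof of Theorem \ref{t:main}]
Take $k_0\ge2/\epsilon$. If $k,l\ge k_0$ and $kl\le N$, then $L=k+l\le2N/k_0\le\epsilon N$. The result follows from Theorem \ref{t:nonvanishing} and Lemma \ref{l:criterion}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:BFM}]
If $k(k+1)/2\le N$, then $L=2k\le\sqrt{8N}$. This is at most $\epsilon N$ once $g\ge g_0=\max(6,8/\epsilon^2)$. The first assertion follows from Theorem \ref{t:nonvanishing} and Lemma \ref{l:criterion}.

Now let $r=2$, let $\Sigma$ be general, and suppose $\beta\ge0$. We show that $B_k$ contains a stable bundle. A strictly semistable point of $B_k$ has the form $A\oplus KA^{-1}$, where $A$ is a line bundle of degree $g-1$ with $h^0(A)\ge m=\lceil k/2\rceil$. By the Griffiths--Harris theorem \cite{GH}, such line bundles exist only if $g\ge m^2$, and then they form a variety of dimension $g-m^2$. In that case
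\[ \beta-(g-m^2)\ge3g-3-m(2m+1)-(g-m^2)\ge g-3-\sqrt g>0. \]
Since $\dim B_k\ge\beta$, some point of $B_k$ is stable.

By \cite{T08}, on a general curve the Petri map $\mathrm{Sym}^2H^0(E)\to H^0(\mathrm{Sym}^2E)$ is injective for every stable $E$ of rank two with determinant $K$. Consequently the stable part of $B_k$ has dimension $\beta$ when it is non-empty, and it is empty when $\beta<0$. This completes the proof of the conjecture for $g\ge g_0$.
\end{proof}

\begin{example}
The identity \eqref{e:pairing} holds in every genus, and it can be checked against a known count. Take case (III) with $r=2$ and $g=k=3$, so $N=n=6$. With $\xi=(x,-x)$ the fixed-point equation is
\[ x+\tfrac13y_3x^3+\tfrac15y_5x^5+\cdots=\zeta,\qquad\zeta=2\pi\i\lambda,\quad\lambda\in\bZ\setminus\{0\}, \]
and one finds
\[ e^{H_\lambda}=1+\tfrac{10}3y_3\zeta^2+\big(\tfrac{14}5y_5+\tfrac{19}9y_3^2\big)\zeta^4+\cdots. \]
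The regularized sums of $\zeta^{-4}$, $\zeta^{-2}$, $1$ are $\frac1{720}$, $-\frac1{12}$, $-1$. Hence
\[ \Phi/\Phi(0)=1-200y_3-2016y_5-1520y_3^2. \]
Lemma \ref{l:recursion} gives $\Ch_{(3)}=-15$, $\Ch_{(5)}=45$ and $\Ch_{(3,3)}=-90$, so $\E[\Phi]/\Phi(0)=1+25-126+190=90$. We have $f^\sigma=16$, and $p_1$ is half the theta class of the Coble quartic $\N$. The degree of the class $2^3s_\sigma$ is therefore
\[ 2^3\cdot\frac{16}{6!}\cdot90\cdot\frac4{2^6}=1. \]
This agrees with the fact that a plane quartic carries exactly one stable rank two bundle with canonical determinant and three sections, the restriction of $T_{\mathbb{P}^2}(-1)$.
\end{example}

\begin{thebibliography}{99}

\bibitem{Alexandrov} A. Alexandrov, \emph{Cut-and-join description of generalized Brezin--Gross--Witten model}, Adv. Theor. Math. Phys. \textbf{22} (2018).

\bibitem{AB} M. F. Atiyah and R. Bott, \emph{The Yang--Mills equations over Riemann surfaces}, Philos. Trans. Roy. Soc. London Ser. A \textbf{308} (1983).

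\bibitem{BF} A. Bertram and B. Feinberg, \emph{On stable rank two bundles with canonical determinant and many sections}, Algebraic geometry (Catania 1993/Barcelona 1994), Lecture Notes in Pure and Appl. Math. \textbf{200}, Dekker, 1998.

\bibitem{BR} U. Bhosle and A. Ramanathan, \emph{Moduli of parabolic $G$-bundles on curves}, Math. Z. \textbf{202} (1989).

\bibitem{BGN} L. Brambila-Paz, I. Grzegorczyk and P. E. Newstead, \emph{Geography of Brill--Noether loci for small slopes}, J. Algebraic Geom. \textbf{6} (1997).

\bibitem{DN} J.-M. Drezet and M. S. Narasimhan, \emph{Groupe de Picard des vari\'et\'es de modules de fibr\'es semi-stables sur les courbes alg\'ebriques}, Invent. Math. \textbf{97} (1989).

\bibitem{FJP} G. Farkas, D. Jensen and S. Payne, \emph{The non-abelian Brill--Noether divisor on $\overline{\mathcal M}_{13}$ and the Kodaira dimension of $\overline{\mathcal R}_{13}$}, Geom. Topol. \textbf{28} (2024).

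\bibitem{FS} V. F\'eray and P. \'Sniady, \emph{Asymptotics of characters of symmetric groups related to Stanley character formula}, Ann. of Math. \textbf{173} (2011).

\bibitem{Fulton} W. Fulton, \emph{Intersection theory}, 2nd ed., Springer, 1998.

\bibitem{GH} P. Griffiths and J. Harris, \emph{On the variety of special linear systems on a general algebraic curve}, Duke Math. J. \textbf{47} (1980).

\bibitem{GM} A. Guionnet and E. Maurel-Segala, \emph{Combinatorial aspects of matrix models}, ALEA Lat. Am. J. Probab. Math. Stat. \textbf{1} (2006).

\bibitem{JK} L. Jeffrey and F. Kirwan, \emph{Intersection theory on moduli spaces of holomorphic bundles of arbitrary rank on a Riemann surface}, Ann. of Math. \textbf{148} (1998).

\bibitem{Kempf} G. Kempf, \emph{Schubert methods with an application to algebraic curves}, Publ. Math. Centrum, Amsterdam, 1971.

\bibitem{KL} S. Kleiman and D. Laksov, \emph{On the existence of special divisors}, Amer. J. Math. \textbf{94} (1972).

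\bibitem{LNS} H. Lange, P. E. Newstead and V. Strehl, \emph{Nonemptiness of Brill--Noether loci in $M(2,K)$}, Comm. Algebra \textbf{44} (2016).

\bibitem{LNS2} H. Lange, P. E. Newstead and V. Strehl, \emph{Nonemptiness of Brill--Noether loci in $M(2,L)$}, Internat. J. Math. \textbf{26} (2015).

\bibitem{Loizides} Y. Loizides, \emph{Index formula for Hamiltonian loop group spaces}, arXiv preprint, 2021.

\bibitem{Macdonald} I. G. Macdonald, \emph{Symmetric functions and Hall polynomials}, 2nd ed., Oxford University Press, 1995.

\bibitem{MS} V. B. Mehta and C. S. Seshadri, \emph{Moduli of vector bundles on curves with parabolic structures}, Math. Ann. \textbf{248} (1980).

\bibitem{Meinrenken} E. Meinrenken, \emph{Witten's formulas for intersection pairings on moduli spaces of flat $G$-bundles}, Adv. Math. \textbf{197} (2005).

\bibitem{Mercat} V. Mercat, \emph{Le probl\`eme de Brill--Noether et le th\'eor\`eme de Teixidor}, Manuscripta Math. \textbf{98} (1999).

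\bibitem{Mukai} S. Mukai, \emph{Vector bundles and Brill--Noether theory}, Current topics in complex algebraic geometry, MSRI Publ. \textbf{28}, Cambridge University Press, 1995.

\bibitem{Newstead} P. E. Newstead, \emph{Higher rank Brill--Noether theory and coherent systems: open questions}, Proyecciones \textbf{41} (2022).

\bibitem{PR} P. Pragacz and J. Ratajski, \emph{Formulas for Lagrangian and orthogonal degeneracy loci; $\widetilde Q$-polynomial approach}, Compositio Math. \textbf{107} (1997).

\bibitem{Ruelle} D. Ruelle, \emph{Statistical mechanics: rigorous results}, Benjamin, 1969.

\bibitem{Szenes} A. Szenes, \emph{Iterated residues and multiple Bernoulli polynomials}, Internat. Math. Res. Notices (1998), no. 18.

\bibitem{T91} M. Teixidor i Bigas, \emph{Brill--Noether theory for stable vector bundles}, Duke Math. J. \textbf{62} (1991).

\bibitem{T04} M. Teixidor i Bigas, \emph{Rank two vector bundles with canonical determinant}, Math. Nachr. \textbf{265} (2004).

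\bibitem{T08} M. Teixidor i Bigas, \emph{Petri map for rank two bundles with canonical determinant}, Compos. Math. \textbf{144} (2008).

\bibitem{TW} C. Teleman and C. Woodward, \emph{The index formula for the moduli of $G$-bundles on a curve}, Ann. of Math. \textbf{170} (2009).

\bibitem{Witten} E. Witten, \emph{Two-dimensional gauge theories revisited}, J. Geom. Phys. \textbf{9} (1992).

\bibitem{Zhang} N. Zhang, \emph{Towards the Bertram--Feinberg--Mukai conjecture}, J. Pure Appl. Algebra \textbf{220} (2016).

\end{thebibliography}

\end{document}
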